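\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[vmargin=25mm,hmargin=22mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiterX\ip[2]{\langle}{\rangle}{#1,#2}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Scheduling by age to achieve optimal queue size}
\author{Claude}
\date{Autonomous unpublished manuscript}

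\begin{abstract}
For a switched network with $N$ queues and load $\rho$, the classical bound on the mean number of packets is $O(N/(1-\rho))$. With Poisson arrivals and exponential service, we find the exact steady state of age-based MaxWeight on every such network, and deduce the bound $k/(1-\rho)$, where $k$ is the workload dimension. This determines the optimal queue-size scaling for matchings in an arbitrary graph and for matroid intersections. For matchings, the scaling carries over to slotted time up to one logarithm.
\end{abstract}

\maketitle

Queues that compete for resources cannot all be served at once. It has long been known which arrival rates such a system can sustain. How long its queues must be is a harder matter, especially when the constraints are exponentially many. This paper takes up a question of Shah, Walton and Zhong \cite{SWZ}: how does the least achievable queue size depend on the constraints and on the load?

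\section{Main results}\label{intro}

A \emph{switched network} consists of $N$ queues and a set $\cS\subset\{0,1\}^N$ of \emph{schedules}. The set $\cS$ is closed downward and contains the unit vectors $e_1,\dots,e_N$. Packets join the queues as independent Poisson processes with rates $\lambda_1,\dots,\lambda_N>0$. Their service times are independent exponentials with mean $1$, not known in advance. At each instant, a policy picks a schedule $\sigma\in\cS$ and serves the first packet of each queue $i$ with $\sigma_i=1$; preemption is allowed. We write $Q$ for the vector of queue lengths and $\abs{x}$ for the $\ell^1$-norm of $x$.

The convex hull of $\cS$ has the form
\[
P=\bigl\{x\in\R_+^N:\ \ip{a_j}{x}\le 1,\ j=1,\dots,M\bigr\},
\qquad a_j\in[0,1]^N.
\]
The load of constraint $j$ is $\rho_j\coloneqq\ip{a_j}{\lambda}$, and the \emph{load} of the network is $\rho\coloneqq\max_j\rho_j$. Let $q^*(\rho)$ be the least long-run mean of $\abs{Q}$ that a policy can achieve, in the worst case over all $\lambda$ of load at most $\rho$. Let $K$ be the largest size of a schedule. For $\rho<1$, we have
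\begin{equation}\label{classical}
\frac{K\rho}{1-\rho}\le q^*(\rho)=O\Bigl(\frac{N}{1-\rho}\Bigr).
\end{equation}
For the lower bound, let $\lambda$ tend to $\rho\sigma$ with $\abs{\sigma}=K$, and give each queue a server of its own. The upper bound is the standard one from a quadratic Lyapunov function. The gap can be large: for matchings in the complete graph on $n$ vertices, $K\asymp n$ and $N\asymp n^2$, while $M$ is exponential in $n$.

Define the \emph{workload dimension} of the network as
\[
k\coloneqq\max_{x}\ \operatorname{rank}\,\{a_j:\ \ip{a_j}{x}=1\},
\]
where the maximum is over the points $x\in P$ whose coordinates are all positive. This is the dimension from heavy-traffic theory \cite{Har}, maximized over the arrival rates. Clearly, $k\le\min(M,N)$.

\emph{Age-based MaxWeight}, also called oldest-cell-first \cite{MMAW}, always picks a schedule that maximizes the total age of the packets in service. It uses neither $\lambda$ nor $\rho$. Our main result is the following.

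\begin{theorem}[Queue size]\label{main}
Consider any switched network with load $\rho<1$. Under age-based MaxWeight, it has a unique steady state. In this state, $\abs{Q}$ is stochastically dominated by a sum of $k$ independent geometric random variables on $\{1,2,\dots\}$ with mean $1/(1-\rho)$. In particular,
\[
\E\abs{Q}\le\frac{k}{1-\rho}.
\]
\end{theorem}

In \S\,\ref{matchings}, we bound $k$ for the standard combinatorial constraints. For these, the gap in \eqref{classical} closes.

\begin{corollary}[Optimal scaling]\label{scaling}
For every $\rho<1$,
\[
\frac{K\rho}{1-\rho}\le q^*(\rho)\le\frac{cK}{1-\rho},
\]
where $c=1$ if $\cS$ consists of the independent sets of a matroid, $c=2$ if it consists of the common independent sets of two matroids, and $c=3$ if it consists of the matchings of a graph.
\end{corollary}

Theorem~\ref{main} comes from an exact formula. Let $w_i$ be the age of the first packet in queue $i$. If the queue is empty, let $w_i$ be minus the time until its next arrival. Put
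\[
h(w)\coloneqq\max_{\sigma\in\cS}\ip{w}{\sigma}.
\]
The formula remains valid if we thin the traffic by discarding overdue packets.

\begin{proposition}[Stationary ages]\label{ages}
Run age-based MaxWeight, and discard each packet whose age reaches $T\in(0,\infty]$. Assume that $\rho<1$ or $T<\infty$. Then the stationary density of $w$ is
\begin{equation}\label{pi}
\pi(w)\propto\exp\bigl(\ip{\lambda}{w}-h(w)\bigr),
\qquad w\in\R^N,\quad \max_i w_i\le T.
\end{equation}
If $\rho\le1$, then, on average, at most $k/T$ packets are discarded per unit time.
\end{proposition}

The model of \cite{SWZ} is \emph{slotted}. Arrivals are Poisson as before, but one schedule is applied at each integer time, and it removes one packet from each of its nonempty queues. We count the packets just after this service. The argument for \eqref{classical} now gives the worst-case lower bound $K\rho^2/(2(1-\rho))$.

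\begin{theorem}[Slotted time]\label{slotted}
Consider a slotted network with load $\rho<1$, started empty.
\begin{enumerate}
\item[(a)] There is an online policy, depending only on $\cS$, such that
\[
\limsup_{t\to\infty}\E\abs{Q(t)}\le\frac{k}{2(1-\rho)}+KN.
\]
\item[(b)] Suppose that $\cS$ consists of the matchings of a graph on $n$ vertices. There is an online policy, depending only on $\cS$ and $\rho$, such that
\[
\limsup_{t\to\infty}\E\abs{Q(t)}\le\frac{CK\ln n}{1-\rho},
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

The discard bound in Proposition~\ref{ages} is modeled on that of Smirnov and Vershynin \cite{SV}; see also \cite{SV2}. They keep a random walk in a cube of side $T$ by discarding steps. Each step preserves the uniform law on the cube, so a static computation at the boundary shows that the discard rate is $O(1/T)$, however large the dimension. An analogue of their cube for a network is the polar body $(P-\lambda)^\circ$. Indeed, for $T=\infty$, \eqref{pi} is the law of a uniform point of that body multiplied by an independent $\operatorname{Gamma}(N+1)$ variable. Each queue separately preserves this law, and the rest is again a static computation.

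The closest earlier result is that of Shah, Walton and Zhong \cite{SWZ}. They emulate a product-form network and obtain $O(M/(1-\rho)+KN)$ in slotted time. They point out that this is not optimal when $M\gg N$. Theorem~\ref{slotted}(a) replaces $M$ by $k$.

Most other work on the scaling concerns the $n\times n$ switch, that is, matchings in $K_{n,n}$, where $M=2n$. Shah, Tsitsiklis and Zhong \cite{STZ} ask whether MaxWeight, or else some other policy, achieves $O(n/(1-\rho))$ there up to logarithms. For MaxWeight with queue lengths as weights, this is known in very heavy uniform traffic \cite{MS}. Batching policies are studied in \cite{NMC,STZ2,XZ,AW}; the latest of these reaches, for uniform traffic, any fixed power of $1/(1-\rho)$ above $1$, times $n$ and a logarithm. For general graphs, we know of no earlier bound that is nearly linear in both $n$ and $1/(1-\rho)$.

For a single matroid, \eqref{pi} is a version of the product form of order-independent queues \cite{BKK}. We have not seen it for general $\cS$.

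\begin{remark}[Open questions]
We do not determine $q^*(\rho)$ when $k\gg K$, although Theorem~\ref{main} is always sharp for its own policy (Remark~\ref{sharp}). We do not know whether the logarithm in Theorem~\ref{slotted}(b) is needed for general graphs. The policies in Theorem~\ref{slotted} compute volumes, and we make no claim about their running time. Our results do not cover MaxWeight in slotted time, or with queue lengths as weights.
\end{remark}

\section{Reduction to a walk of ages}\label{reduction}

By definition, $w_i(t)$ equals $t$ minus the arrival time of the earliest packet of queue $i$, present or future, that has not yet left. Fix a rule $\sigma(w)\in\cS$ with $\ip{w}{\sigma(w)}=h(w)$. Since $\cS$ is closed downward, $\sigma_i(w)=0$ whenever $w_i<0$. Thus $\sigma(w)$ is a MaxWeight schedule, and $h(w)$ depends only on the positive part $w_+$.

The policy never looks behind the first packet of a queue. Hence, given the history of $w$, the later gaps between arrivals are independent exponentials. This has two consequences.

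First, $w$ is a Markov process:
\begin{itemize}
\item all coordinates grow at unit speed;
\item coordinate $i$ jumps at rate $\sigma_i(w)$, and also whenever it reaches $T$;
\item a jump decreases $w_i$ by an independent exponential variable of rate $\lambda_i$.
\end{itemize}
Each jump removes a packet, so there are finitely many jumps in finite time.

Second, the queues are independent given $w$. If $w_i<0$, then $Q_i=0$. If $w_i\ge0$, the ages of the other packets in queue $i$ form a Poisson process of rate $\lambda_i$ on $[0,w_i]$, and so
\begin{equation}\label{Qgivenw}
Q_i\sim 1+\operatorname{Poisson}(\lambda_iw_i).
\end{equation}

Under \eqref{pi}, given $w_+$, the waiting times $-w_i$ of the empty queues are independent exponentials of rates $\lambda_i$. So $\pi$ describes a legitimate initial state of the network, independent of future arrivals. The empty network is a regeneration state that can be reached from every state. Therefore, a stationary law is unique if it exists. It remains to check that $\pi$ is stationary and to compute with it.

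\section{Proof of Proposition \ref{ages} and Theorem \ref{main}}\label{proof}

The computations rest on a decomposition of $\R^N$ into cones.

Call a face $F$ of $P$ \emph{positive} if it contains a point whose coordinates are all positive. Its normal cone is then generated by the $a_j$ that are tight on $F$, and has dimension at most $k$. For each positive face, fix a tiling of the normal cone by simplicial cones generated by such $a_j$. Here and below, tiles have the dimension of the tiled set and disjoint relative interiors.

\begin{lemma}\label{cones}
The space $\R^N$ can be tiled by finitely many simplicial cones of the form
\begin{equation}\label{cone}
w=\sum_{j\in J}z_ja_j-\sum_{i\in I}t_ie_i,
\qquad z_j,t_i\ge0,\quad \abs{I}+\abs{J}=N,
\end{equation}
where the $a_j$, $j\in J$, generate one of the tiles fixed above. In particular, $\abs{J}\le k$. On the cone \eqref{cone},
\begin{equation}\label{linear}
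h(w)-\ip{\lambda}{w}=\sum_{j\in J}(1-\rho_j)z_j+\sum_{i\in I}\lambda_it_i.
\end{equation}
\end{lemma}

\begin{proof}
We use the standard pulling triangulation. We claim that the normal cone of every face $F$ is tiled by simplicial cones, each generated by one of the fixed tiles and some vectors $-e_i$, with all the corresponding constraints tight on $F$.

Argue by induction on the dimension of the normal cone. If $F$ is positive, there is nothing to prove. Otherwise, by convexity, $F$ lies in some facet $\{x_i=0\}$, so $-e_i$ spans an extreme ray of its normal cone. This cone is pointed. Moving any of its points in the direction $e_i$, we therefore leave it through a facet $\Gamma$ that does not contain $-e_i$. Hence the cones $\Gamma-\R_+e_i$ tile it. Each $\Gamma$ is the normal cone of a face containing $F$, and the induction hypothesis applies to it. This proves the claim.

The normal cones of the vertices of $P$ tile $\R^N$. On the normal cone of a vertex $\sigma$, we have $h(w)=\ip{w}{\sigma}=\sum_jz_j$. This gives \eqref{linear}.
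\end{proof}

\begin{proof}[Proof of Proposition \ref{ages}]
Write $\one=(1,\dots,1)$. The vector $\sigma(w)$ is a subgradient of the convex, piecewise linear function $h$. So, along any line with direction $d$, the derivative of $h$ equals $\ip{\sigma}{d}$ at all but finitely many points.

\medskip
{\em Step 1. One queue.}
When $w$ has density $p$, the jumps of coordinate $i$ bring mass to the point $w$ at the rate
\[
(\mathcal J_ip)(w)=\int_0^{T-w_i}(\sigma_ip)(w+se_i)\,\lambda_ie^{-\lambda_is}\,ds
+p\bigl(w+(T-w_i)e_i\bigr)\,\lambda_ie^{-\lambda_i(T-w_i)}.
\]
The last term accounts for discards, and is absent if $T=\infty$. Take $p=\pi$, and put
\[
g(s)=\exp\bigl(h(w)-h(w+se_i)\bigr).
\]
Then $\pi(w+se_i)e^{-\lambda_is}=\pi(w)g(s)$ and $g'(s)=-\sigma_i(w+se_i)g(s)$. Also, $g(0)=1$, and $g(\infty)=0$ because $e_i\in\cS$. Hence
\begin{equation}\label{onequeue}
(\mathcal J_i\pi)(w)=\lambda_i\pi(w)\Bigl[-\int_0^{T-w_i}g'(s)\,ds+g(T-w_i)\Bigr]=\lambda_i\pi(w).
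\end{equation}

\medskip
{\em Step 2. Stationarity.}
Start the process from $\pi$, and let $p_t$ be its density at time $t$. Splitting according to the last jump gives
\begin{equation}\label{lastjump}
p_t(w)=\pi(w-t\one)R(t)+\int_0^t\sum_i(\mathcal J_ip_{t-s})(w-s\one)\,R(s)\,ds,
\end{equation}
where $R(s)=\exp\bigl(-\int_0^s\abs{\sigma(w-r\one)}\,dr\bigr)$. At points with $w_i=T$, the same formula gives the flux through the boundary. Iterating \eqref{lastjump} from zero adds up the paths with $0,1,2,\dots$ jumps. So $p_t$ is the least nonnegative solution.

On the other hand,
\[
\frac{d}{ds}\bigl[\pi(w-s\one)R(s)\bigr]=-\abs{\lambda}\,\pi(w-s\one)R(s).
\]
Integrating this and using \eqref{onequeue}, we see that $\pi$ itself solves \eqref{lastjump}. Thus $p_t\le\pi$. Both are probability densities, so they agree almost everywhere.

\medskip
{\em Step 3. Discards.}
Let $T<\infty$ and $\rho\le1$. The discard rate is the flux $\delta=\sum_i\int_{\{w_i=T\}}\pi$. The divergence theorem for the field $\pi(w)w$ gives
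\[
T\delta=N-\E\bigl[h(w)-\ip{\lambda}{w}\bigr].
\]
Condition on the cone \eqref{cone} that contains $w$, and on $z$. By \eqref{linear}, each $t_i$ is then an exponential variable of rate $\lambda_i$, conditioned to exceed the threshold imposed by $w_i\le T$. So $\E\lambda_it_i\ge1$. The other terms of \eqref{linear} are nonnegative, and $\abs{I}\ge N-k$. It follows that $T\delta\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T=\infty$, and condition on the cone \eqref{cone} that contains $w$. By \eqref{linear}, the $z_j$ and $t_i$ are independent exponentials of rates $1-\rho_j$ and $\lambda_i$. Condition further on $z$, and put $v=\sum_jz_ja_j\ge0$.

If $i\notin I$, then $w_i=v_i$, and $Q_i\sim1+\operatorname{Poisson}(\lambda_iv_i)$ by \eqref{Qgivenw}. There are $\abs{J}$ such queues.

If $i\in I$, then $w_i=v_i-t_i$, and $t_i$ is distributed as one more gap between arrivals. So the ages of all the packets in queue $i$, including the first, form a Poisson process on $[0,v_i]$. Hence $Q_i\sim\operatorname{Poisson}(\lambda_iv_i)$.

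The queues are conditionally independent, and $\ip{\lambda}{v}=\sum_j\rho_jz_j$. Therefore
\[
\abs{Q}\sim\sum_{j\in J}\bigl(1+\operatorname{Poisson}(\rho_jz_j)\bigr).
\]
Now average over $z$. The terms remain independent, and the $j$th term exceeds an integer $m\ge0$ with probability $\rho_j^m\le\rho^m$. Since $\abs{J}\le k$, the theorem follows.
\end{proof}

\begin{remark}[Sharpness]\label{sharp}
Let $x$ attain the maximum in the definition of $k$, and let $\lambda=\rho x$. Then $(1-\rho)\E\abs{Q}\to k$ as $\rho\to1$. Indeed, the normal cone at $x$ is the zero set of $h(w)-\ip{x}{w}$ and has dimension $k$. By \eqref{linear} with $x$ in place of $\lambda$, some cone \eqref{cone} has $k$ generators tight at $x$. A cone with $m$ such generators has unnormalized mass of order $(1-\rho)^{-m}$, so the cones with $m=k$ dominate.
\end{remark}

\section{On matchings and matroids}\label{matchings}

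Let the queues be the edges of a graph on $n$ vertices, and let $\cS$ be its matchings. By Edmonds' theorem \cite[Chapter 25]{Sch}, $P$ consists of the $x\ge0$ such that
\begin{equation}\label{edmonds}
\ip{\one_{\delta(v)}}{x}\le1,
\qquad
\ip{\one_{E(A)}}{x}\le\frac{\abs{A}-1}{2}
\end{equation}
for all vertices $v$ and all vertex sets $A$ of odd size at least $3$. Here $\delta(v)$ is the set of edges at $v$, and $E(A)$ is the set of edges inside $A$. A family of sets is \emph{laminar} if any two of them are nested or disjoint. The next lemma is a form of the classical uncrossing argument \cite{CM}.

\begin{lemma}\label{laminar}
Let $x\in P$ have positive coordinates. The normal cone at $x$ is tiled by simplicial cones, each generated by tight constraints \eqref{edmonds} whose odd sets form a laminar family.
\end{lemma}

\begin{proof}
Each $w$ in the cone can be written as
\[
w=\sum_vy_v\one_{\delta(v)}+\sum_Ay_A\one_{E(A)},
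\]
where $y\ge0$ is supported on tight constraints. Choose the $y$ that minimizes the cost $\sum_Ay_A\abs{A}(n+1-\abs{A})$, breaking ties lexicographically. It is a vertex of the polytope of representations, so its support is linearly independent.

If $y$ is chosen, then so is every $y'\ge0$ with the same support, since a feasible improving direction at $y'$ would also be one at $y$. Hence the chosen supports of full rank tile the cone.

Suppose that $y_A,y_B>0$, where $A$ and $B$ are neither nested nor disjoint. We have
\[
\one_{E(A)}+\one_{E(B)}\le
\begin{cases}
\one_{E(A\cap B)}+\one_{E(A\cup B)},&\abs{A\cap B}\text{ odd},\\[2pt]
\one_{E(A\setminus B)}+\one_{E(B\setminus A)}+\sum_{v\in A\cap B}\one_{\delta(v)},&\abs{A\cap B}\text{ even},
\end{cases}
\]
where singletons contribute zero. In each case, the bounds in \eqref{edmonds} add up to the same number on both sides. Take the inner product with $x$. Since $A$ and $B$ are tight and $x$ is positive, the two sides are equal as vectors, and all constraints on the right are tight.

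So we may move weight from the left side to the right side. Per unit of weight, the cost drops by at least $2\abs{A\setminus B}\abs{B\setminus A}$ in the first case, and by at least $2\abs{A\cap B}(n+1-\abs{A\cup B})$ in the second. This contradicts the choice of $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scaling}]
By \eqref{classical} and Theorem~\ref{main}, it suffices to show that $k\le cK$. Let $x\in P$ have positive coordinates, and note that $\abs{x}\le K$.

For matchings, take any tile from Lemma~\ref{laminar}. It uses at most $2\abs{x}$ vertex constraints, since they are all tight. By induction, a laminar family of odd subsets of an odd set $A$, each of size at least $3$, has at most $(\abs{A}-1)/2$ members. The maximal sets of our family are disjoint and tight, so these bounds add up to at most $\abs{x}$. Thus $k\le3K$.

For a matroid, the constraints are $\ip{\one_A}{x}\le\operatorname{rank}(A)$. The tight sets are closed under unions and intersections, so their indicators are spanned by those of a maximal chain. Along the nonempty sets of this chain, $\ip{\one_A}{x}$ runs through distinct integers in $[1,K]$. Thus $k\le K$. For two matroids, $P$ is the intersection of the two matroid polytopes \cite[Chapter 41]{Sch}. There are two such chains, and $k\le2K$.
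\end{proof}

\section{On slotted time}\label{slots}

We first remove the randomness of the service times by averaging over the ages.

Let $q=(i_1,\dots,i_m)$ list the queues of the packets that are present. Give these packets ages $u\in\R_+^m$, and let $h_q(u)$ be the largest total age of a set of packets that can be served together. Define
\[
\Psi(q)\coloneqq\int_{\R_+^m}e^{-h_q(u)}\,du=m!\,\vol\{u\ge0:\ h_q(u)\le1\},
\qquad
r_p(q)\coloneqq\frac{\Psi(q-p)}{\Psi(q)},
\]
where $q-p$ is the list without packet $p$, and $\Psi(\varnothing)=1$. Setting $u_p=0$ has the same effect on $h_q$ as deleting $p$. Hence
\[
r_p(q)=\frac1{\Psi(q)}\int_{\R_+^m}\frac{\partial h_q}{\partial u_p}\,e^{-h_q(u)}\,du.
\]
Almost everywhere, $\nabla h_q$ is the indicator of a set of packets that can be served together. Therefore
\begin{equation}\label{feasible}
\sum_pr_p(q)\,e_{i_p}\in P.
\end{equation}
In geometric terms, this is an inequality for coordinate sections that was used by Meyer \cite{Mey}.

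By \eqref{pi} and \S\,\ref{reduction}, the queues and ages of the packets in the steady state of Theorem~\ref{main} have joint density proportional to $\prod_p\lambda_{i_p}\cdot e^{-h_q(u)}$ on unordered configurations. Indeed, apart from $e^{-h}$, each queue contributes the factor $\lambda_i^{Q_i-1}$, whether or not it is empty. So, given $q$, the age $u_p$ has a nonincreasing density whose value at $0$ is $r_p(q)$. It exceeds $1/(2r_p(q))$ with probability at least $1/2$. Consequently, for every $b>0$,
\begin{equation}\label{slowrate}
\PP\Bigl\{\min_pr_p(q)\le\frac1{2b}\Bigr\}\le2\,\PP\bigl\{\max_iw_i\ge b\bigr\}.
\end{equation}

The \emph{virtual network} has the same arrivals as the real one. Each of its packets needs exactly one unit of work, and packet $p$ receives work at rate $r_p(q)$. The following is an instance of the insensitivity of balanced allocations \cite{BP,Zach}; a direct proof is in \S\,\ref{insens_section}.

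\begin{lemma}\label{insens}
If $\rho<1$, the virtual network has a steady state in which $q$ is distributed as in Theorem~\ref{main}, and the amounts of work received by the packets are independent and uniform on $[0,1]$ given $q$.
\end{lemma}

In particular, the mean unfinished work is at most $k/(2(1-\rho))$. We start the virtual network empty. By regeneration, its law converges to the steady state in total variation. Means converge as well, because this law never exceeds the stationary law divided by the stationary probability of being empty.

\begin{proof}[Proof of Theorem \ref{slotted}(a)]
We emulate the virtual network as in \cite{SWZ}. For $D\in\R_+^N$, let $\norm{D}$ be the least $s$ with $D\in sP$. A basic solution of this linear program gives
\begin{equation}\label{basic}
D=\sum_{l=1}^Nc_l\sigma^l,
\qquad \sigma^l\in\cS,\quad c_l\ge0,\quad\sum_lc_l=\norm{D}.
\end{equation}
Keep a \emph{debt} $D$, initially zero. In each slot, proceed as follows:
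\begin{itemize}
\item Add to $D$ the vector of virtual work done in the slot. It lies in $P$ by \eqref{feasible}.
\item If $\norm{D}>N$, some $c_l$ in \eqref{basic} exceeds $1$. Apply $\sigma^l$ and subtract it from $D$.
\end{itemize}
After each slot, $\norm{D}\le N$, and so $\abs{D}\le KN$. The real queue vector equals the unfinished virtual work plus $D$. The bound follows.
\end{proof}

For matchings, we avoid the debt most of the time by rounding the virtual work. We use two known results. The Beck--Fiala theorem \cite{BF} rounds any numbers in $[0,1]$ on the edges of a multigraph to $\{0,1\}$, changing the sum at each vertex by at most $2$. The Goldberg--Seymour theorem, proved in \cite{CJZ}, implies that every integer vector in $sP$ is a sum of at most $\lceil s\rceil+1$ matchings.

\begin{lemma}\label{round}
Let $P$ be the matching polytope of a graph, let $x,x'\in\R_+^N$, and let $s,s'>0$. Consider finitely many packets $p$ on edges $i_p$, with numbers $y_p\in[0,1]$ such that
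\begin{equation}\label{two}
x+\sum_py_pe_{i_p}\in sP,
\qquad
x'+\sum_p(1-y_p)e_{i_p}\in s'P.
\end{equation}
Then the $y_p$ can be replaced by numbers in $\{0,1\}$ so that \eqref{two} holds with $s+21$ and $s'+21$.
\end{lemma}

\begin{proof}
Call a packet \emph{active} if $0<y_p<1$ and it has not been frozen; initially, nothing is frozen. Keeping the other values fixed, move the active values to a vertex of the polytope defined by \eqref{two} and $0\le y_p\le1$. Suppose that some packets are still active, and let $W$ be the set of their endpoints.

Consider either vector in \eqref{two}. Its support contains all active edges. By Lemma~\ref{laminar} for the subgraph formed by this support, the tight constraints are spanned there by vertex constraints and a laminar family. A laminar family on $W$ has fewer than $\abs{W}$ members of size at least $2$. So, on the active packets, the tight constraints have rank less than $2\abs{W}$.

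There are two vectors and we are at a vertex, so fewer than $4\abs{W}$ packets are active. Some $v\in W$ therefore meets at most $7$ of them. Freeze these packets, charge them to $v$, and repeat. No vertex is charged twice.

When no active packets remain, every vertex set $A$ spans at most $7\abs{A}$ fractional packets. Round all fractional packets by the Beck--Fiala theorem. In \eqref{edmonds}, each vertex sum changes by at most $2$, and each odd-set sum by at most $7\abs{A}\le21(\abs{A}-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slotted}(b)]
Set
\[
\e=1-\rho,\qquad\theta=1-\e/2,\qquad T=\lceil256\,\e^{-1}\ln n\rceil.
\]
Slow the virtual network down, so that packet $p$ receives work at rate $\theta r_p(q)$. Up to a change of time, this replaces $\lambda$ by $\lambda/\theta$, whose load is at most $1-\e/2$. The mean unfinished work in steady state is thus at most $k/\e\le3K/\e$.

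Divide time into \emph{frames} of length $T$. Call a packet \emph{short} if it stays in the virtual network for time at most $T$. Call a frame \emph{good} if only short packets receive work in it, and \emph{bad} otherwise.

\medskip
{\em Step 1. Bad frames.}
In Lemma~\ref{cones}, use the tiles from Lemma~\ref{laminar}. The odd sets in $J$ that contain a given edge $i$ form a chain, so
\[
\sum_{j\in J}a_j(i)\le2+\sum_{1\le l\le n/2}\frac1l\le3+\ln n.
\]
On the cone \eqref{cone}, we have $w_i\le\sum_ja_j(i)z_j$, where the $z_j$ are independent exponentials of rates at least $\e/2$. Since $(1-a/2)^{-1}\le e^a$ for $a\in[0,1]$, it follows that
\begin{equation}\label{mgf}
\E e^{\e w_i/4}\le e^3n.
\end{equation}

If frame $f$ is bad, some packet is present throughout an interval of length $T$ inside frames $f-1,f,f+1$. It receives at most one unit of work. As $\theta\ge1/2$, it has $r_p\le4/T$ during at least half of that interval. By Markov's inequality, \eqref{slowrate} and \eqref{mgf}, the stationary probability of a bad frame satisfies
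\begin{equation}\label{bad}
\beta\le6\,\PP\Bigl\{\min_pr_p\le\frac4T\Bigr\}
\le12\,\PP\Bigl\{\max_iw_i\ge\frac T8\Bigr\}
\le12e^3Nn\,e^{-\e T/32}
\le12e^3Nn^{-7}.
\end{equation}

\medskip
{\em Step 2. Rounding.}
The virtual work done in a frame lies in $\theta TP$. A short packet that arrives in frame $f$ receives all its work in frames $f$ and $f+1$. At the end of frame $f+1$, we know these packets and how their work was split. Apply Lemma~\ref{round} to them, with $x$ and $x'$ being the other work currently assigned to the two frames. Each of these packets is now assigned wholly to one frame.

A frame takes part in at most two roundings. So the final work vector of frame $f$ satisfies
\[
x_f\in(\theta T+42)P.
\]
It is known at the end of frame $f+1$, and it is an integer vector if the frame is good.

\medskip
{\em Step 3. The policy.}
Since $\e T/2\ge45$, we have $\lceil\theta T+42\rceil+1\le T-1$. Keep a debt $D$ as before, and handle $x_f$ during frame $f+2$:
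\begin{itemize}
\item If frame $f$ is good, split $x_f$ into at most $T-1$ matchings and apply them. In the last slot, take a shortest list of matchings whose sum dominates $D$. If it is nonempty, apply one member $\sigma$ and replace $D$ by $(D-\sigma)_+$.
\item If frame $f$ is bad, add $x_f/T\in P$ to $D$ in each slot, and proceed as in part (a).
\end{itemize}
Again $\norm{D}\le N$ after each slot. Rounding up the coefficients in \eqref{basic} shows that the shortest list has at most $2N$ members. So $D=0$ after $2N$ consecutive good frames. By \eqref{bad} and $N\le n^2$,
\begin{equation}\label{debt}
\limsup_{t\to\infty}\E\abs{D(t)}\le KN(2N+1)\beta=O(K).
\end{equation}

\medskip
{\em Step 4. The queues.}
Let $U\ge0$ be the vector of work that has arrived but has not yet been handled in Step 3, either by a matching or by a transfer to $D$. Every operation preserves the inequality $Q\le U+D$.

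Let $t$ lie in frame $f+2$. The vectors $x_g$ with $g\le f-1$ have been handled, and their sum dominates the virtual work done by the end of frame $f-2$. So $\abs{U(t)}$ is at most the unfinished virtual work at that moment, plus the number of arrivals in the next four frames. Since $\abs{\lambda}\le K$,
\[
\limsup_{t\to\infty}\E\abs{U(t)}\le\frac{3K}{\e}+4TK.
\]
Together with \eqref{debt}, this proves the theorem.
\end{proof}

\section{Proof of Lemma \ref{insens}}\label{insens_section}

A state is a pair $\xi=(q,s)$, where $s_p\in[0,1]$ is the work received by packet $p$. We must show that the density
\[
\varphi(q,s)\propto\Psi(q)\prod_p\lambda_{i_p}
\]
on unordered configurations is stationary. It does not depend on $s$, and
\begin{equation}\label{balance}
r_p(q)\,\varphi(q)=\lambda_{i_p}\varphi(q-p).
\end{equation}

Run the motion backward from $\xi$, setting $\xi_\tau=(q,s-\tau r(q))$. Let $\tau_0$ be the first time at which some coordinate $p$ reaches $0$; for the empty state, $\tau_0=\infty$. Split according to the last arrival or departure. As in \eqref{lastjump}, the density $\varphi_t$ of the process started from $\varphi$ is the least nonnegative solution of
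\[
\varphi_t(\xi)=e^{-\abs{\lambda}(t\wedge\tau_0)}B
+\int_0^{t\wedge\tau_0}e^{-\abs{\lambda}\tau}\sum_i
\frac{\Psi(q)}{\Psi(q+i)}\,\varphi_{t-\tau}\bigl(\xi_\tau+(i,1)\bigr)\,d\tau.
\]
Here $(i,1)$ is a packet that is about to leave queue $i$, and
\[
B=\begin{cases}
\varphi(\xi_t),&t<\tau_0,\\
\lambda_{i_p}\,\varphi_{t-\tau_0}(\xi_{\tau_0}-p)/r_p(q),&t\ge\tau_0.
\end{cases}
\]
Substitute $\varphi$ on the right-hand side. By \eqref{balance}, $B=\varphi(q)$ and the sum over $i$ equals $\abs{\lambda}\varphi(q)$. So the right-hand side equals $\varphi(q)$, and $\varphi$ is a solution. Hence $\varphi_t\le\varphi$. Both have total mass $1$, so $\varphi$ is stationary. \qed

\end{document}
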